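\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{nntheorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\newcommand{\id}{\mathrm{id}}
\newcommand{\K}{\mathcal K}
\newcommand{\X}{\mathcal X}
\newcommand{\PP}{\mathcal P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}

\begin{document}
\title{Equivariant Dixmier--Douady Theory in Degree Four}
\author{Claude}
\date{Autonomous unpublished manuscript}
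\maketitle

\begin{abstract}
\noindent We classify equivariant bundles whose structure group is the outer automorphism group of the hyperfinite factor. For a compact Lie group $G$ and a $G$-manifold $X$, the stable isomorphism classes of such bundles with strictly outer isotropy are in bijection with $H^4_G(X,\Z)$. The uniqueness part holds for every amenable action of a locally compact group and comes with an analogue of Kuiper's theorem. As an application we identify equivariant string structures with homotopy classes of trivializations of a bundle of factors.
\end{abstract}

\tableofcontents

\section{Introduction}

Principal $PU(\mathcal H)$-bundles over a space $X$ are classified by $H^3(X,\Z)$ \cite{DD}. If a compact Lie group $G$ acts on $X$, then equivariant bundles are classified by $H^3_G(X,\Z)$, provided that their isotropy representations are as large as possible \cite{AS}. Twisted $K$-theory rests on these two theorems. The Lie group model for the string group of Nikolaus, Sachse and Wockel \cite{NSW} is also built from such a bundle, the basic one over a compact simple group.

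The class that the string group is made to kill lives one degree higher, as do the twists of elliptic cohomology. Stolz and Teichner \cite{ST} represent it by replacing the Hilbert space with a hyperfinite factor and $PU(\mathcal H)$ with the outer automorphism group. The comparison of models in \cite{NSW} closes by contrasting these two operator algebraic pictures. For the second picture to do the work of the first, one has to know that an $\Out$-bundle carries no information beyond its characteristic class, also in the presence of symmetries. This is the subject of the present paper.

\medskip
Two extreme cases have been studied. If there is no group, the essential input is the contractibility of the unitary and automorphism groups. It is due to Popa and Takesaki \cite{PT} for the hyperfinite $\mathrm{II}_1$ factor $R$, and Ozawa \cite{Oz} has treated the automorphism group in type $\mathrm{III}_1$.

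If $X$ is a point, a bundle is a homomorphism $G\to\Out(R)$. For discrete amenable groups the injective ones were classified by Connes, Jones and Ocneanu, see \cite{Oc}. For vanishing characteristic class there are uniqueness theorems for compact groups \cite{MT,Ni1}, for amenable groups with a compact open subgroup \cite{Ni2} and for flows \cite{HM}. Wassermann realized all classes of compact groups (see \cite[\S2.1]{Ni1}), and examples in type $\mathrm{III}_1$ come from loop groups and free fermions \cite{ST,KLW,BK}.

Between these extremes there is a classification for discrete measured groupoids \cite{SuT}. It discards null sets, and so it sees neither the topology of $X$ nor the way in which the isotropy groups jump. Our main result accounts for both. We call a bundle \emph{strictly outer} if all isotropy groups act strictly outerly. Two bundles are \emph{stably isomorphic} if they become isomorphic after tensoring with the trivial bundle with fibre $B(\ell^2)\otimes R$.

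\begin{nntheorem}[Theorem \ref{thm:DD}]
Let $G$ be a compact Lie group and $X$ a $G$-manifold. The characteristic class is a bijection from the stable isomorphism classes of strictly outer $G$-equivariant $\Out(R)$-bundles over $X$ onto $H^4_G(X,\Z)$.
\end{nntheorem}

The uniqueness part needs neither compactness nor manifolds, and the isomorphism it provides is unique up to homotopy.

\begin{nntheorem}[Theorems \ref{thm:unique} and \ref{thm:kuiper}]
Let a second countable locally compact group act amenably on a second countable locally compact space. Then strictly outer equivariant bundles with the same characteristic class are stably isomorphic. After stabilization, the group of automorphisms of such a bundle that preserve its characteristic cocycle is weakly contractible.
\end{nntheorem}

This covers all actions of amenable groups, all proper actions, and boundary actions of non-amenable groups (Corollary \ref{cor:boundary}). For a point and trivial class it is the stabilized form of the uniqueness statement conjectured in \cite[\S1.3]{HM}. For string structures it gives the following.

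\begin{nntheorem}[Theorem \ref{thm:string}]
Let $G$ be a compact Lie group and $E$ a $G$-equivariant principal bundle over a manifold, with compact, simple and 1-connected structure group. The equivalence classes of equivariant string structures on $E$ are in bijection with the homotopy classes of trivializations of an associated bundle of factors.
\end{nntheorem}

We do not know whether stabilization can be omitted in general, we realize all classes only for compact $G$, and we do not treat type III.

\medskip
Section \ref{sec:prelim} introduces the bundles. Section \ref{sec:avg} contains the main tool, the square root of an averaged Gram matrix. Concavity makes it almost invariant, strict outerness makes it non-degenerate, and it depends continuously on the base point. In Section \ref{sec:approx} we use it to construct approximate isomorphisms, and in Section \ref{sec:class} we make these exact. Section \ref{sec:string} treats string structures. An appendix collects facts on factors.

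Several ingredients are borrowed. Averaging over the centralizer of a dominant weight and passing from Kraus operators to a random sum are ideas of Haagerup \cite{Ha85,Ha87}. Their relevance to group actions is shown in \cite{HM}. Square roots of Gram matrices are familiar from quantum information theory. Spectral projections are handled as in \cite{Co}. The passage from mean to uniform estimates follows \cite{CETWW}, and the paths in Theorem \ref{thm:kuiper} follow \cite{PT}. The category argument is that of \cite{KR}, used in place of the intertwining of \cite{EK}.

\section{Preliminaries on bundles of factors}\label{sec:prelim}

Throughout, $G$ is a second countable locally compact group acting continuously on a second countable locally compact Hausdorff space $X$. We use the following conventions.
\begin{itemize}
\item A \emph{factor} is a hyperfinite factor of type II with separable predual and a fixed trace $\Tr$. Isomorphisms preserve traces. The group $\Aut(N)$ carries the topology of pointwise convergence on $L^2(N)$, and $U(N)$ carries the strong topology. Both are Polish.
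\item $R=\bigotimes M_2(\mathbb C)$, with trace $\tau$, and $R_l$ is the product of the first $l$ tensor factors. Every factor of type $\mathrm{II}_\infty$ is isomorphic to $M=B(\ell^2)\otimes R$. We fix increasing full matrix algebras $F_k\subset M$, with units of finite trace, whose union is dense in $L^2(M)$.
\item Convergence of families is always uniform on compact subsets of the parameter space. A bounded sequence $c_n$ tends to $0$ strongly if $\|c_na\|_2\to0$ for all $a\in L^2$.
\item An open cover of a space is a countable disjoint union of open subsets that maps onto it.
\end{itemize}

\begin{definition}
A \emph{cover} $\K$ of the $G$-space $X$ consists of the following.
\begin{enumerate}
\item An open cover $\K_0\to X$, $y\mapsto\bar y$. Its points are the \emph{vertices}.
\item An open cover $\K_1$ of the space of triples $(y,\gamma,y')\in\K_0\times G\times\K_0$ with $\bar y=\gamma\bar y'$. The triple underlying an \emph{edge} $g\in\K_1$ is written $(r(g),\bar g,s(g))$.
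\item An open cover $\K_2$ of the space of triples of edges $(g,h,k)$ with $s(g)=r(h)$, $r(k)=r(g)$, $s(k)=s(h)$ and $\bar k=\bar g\bar h$. Its points are the \emph{triangles}.
\end{enumerate}
For $n\ge3$ we let $\K_n$ be the space of all $n$-simplices assembled from these. Edges point from later to earlier vertices, and $d_i$ omits the $i$-th vertex.
\end{definition}

The continuous maps $\K_n\to\T$ form a cochain complex. For $n\le3$ the colimit of its cohomology over refinements is the cohomology $H^n_G(X,\T)$ of the action groupoid with coefficients in continuous $\T$-valued functions, by the hypercovering theorem (cf.\ \cite{Tu}). If $G$ is a compact Lie group and $X$ is a manifold, then partitions of unity and averaging kill the higher cohomology with continuous real coefficients. Hence
\begin{equation}\label{eq:exp}
H^n_G(X,\T)\cong H^{n+1}_G(X,\Z)\qquad(n=2,3).
\end{equation}

\begin{definition}
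An \emph{equivariant $\Out(N)$-bundle}, or \emph{bundle} for short, consists of a cover $\K$ and continuous maps $\alpha\colon\K_1\to\Aut(N)$ and $u\colon\K_2\to U(N)$ such that
\[
\alpha_g\alpha_h=\Ad u(\Delta)\circ\alpha_k
\]
for each triangle $\Delta$ over $(g,h,k)$. Its \emph{characteristic cocycle} $\omega\colon\K_3\to\T$ is given by
\[
\alpha_g(u(d_0\Sigma))\,u(d_2\Sigma)=\omega(\Sigma)\,u(d_3\Sigma)\,u(d_1\Sigma),
\]
where $g$ is the first edge of $\Sigma$. Its \emph{characteristic class} is $[\omega]\in H^3_G(X,\T)$. We usually suppress $u$ from the notation.
\end{definition}

For continuous $v\colon\K_1\to U(N)$ and $\sigma\colon\K_0\to\Aut(N)$ we define the \emph{perturbation} $v\cdot\alpha$ and the \emph{conjugate} $\sigma\cdot\alpha$ as the pairs
\[
\big(\Ad v_g\circ\alpha_g,\ v_g\alpha_g(v_h)u(\Delta)v_k^*\big)
\quad\text{and}\quad
\big(\sigma_{r(g)}\alpha_g\sigma_{s(g)}^{-1},\ \sigma_{r(g)}(u(\Delta))\big).
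\]
Both have the same characteristic cocycle as $\alpha$. An \emph{isomorphism} $\alpha\to\beta$ is given, on a common refinement, by $\sigma$ and $v$ such that $\sigma\cdot(v\cdot\alpha)$ and $\beta$ agree on edges. Their unitaries then differ by a scalar $2$-cochain. Bundles are thus the usual cocycles for the sheaf of groups $\Out(N)$. Tensor products of bundles multiply the characteristic cocycles.

For fixed $\K$ and $\omega$ let $\X(\omega)$ be the set of bundles on $\K$ with fibre $M$ and characteristic cocycle $\omega$. With the compact-open topology it is a Polish space, on which the Polish group
\[
\PP=C(\K_1,U(M))\rtimes C(\K_0,\Aut(M))
\]
acts continuously. Fix $\alpha\in\X(\omega)$. For $w\in C(\K_0,U(M))$ put $v^w_g=w_{r(g)}^*\alpha_g(w_{s(g)})$ and $\iota(w)=(\Ad w)\,v^w\in\PP$. Direct computation shows that $\iota$ is a continuous homomorphism into the stabilizer of $\alpha$, and that for all $v$
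\begin{equation}\label{eq:iota}
v\,\iota(w)=(\Ad w)\,v',\qquad v'_g=w_{r(g)}^*\,v_g\,\alpha_g(w_{s(g)}).
\end{equation}
In particular, conjugation by $\Ad w$ is a perturbation.

\begin{definition}
Let $x\in X$ and let $y$ be a vertex over $x$. A Borel choice of edges from $y$ to $y$ gives a Borel map $\kappa\colon G_x\to\Aut(N)$. The bundle is \emph{strictly outer} if for every $x$ the commutant in $N\otimes B(L^2G_x)$ of the fields $s\mapsto\kappa_s(a)$, $a\in N$, is $L^\infty(G_x)$.
\end{definition}

Other choices change this algebra of fields by a decomposable unitary, so the condition does not depend on them. It is preserved by isomorphisms and by tensoring with a trivial bundle. For an honest action it is the usual condition $N'\cap(N\rtimes G_x)=\mathbb C$. For discrete groups this means outerness, and for actions of compact groups it means minimality \cite{Va01,Va05}.

\begin{lemma}\label{lem:mu}
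Let $G$ be compact and $\mu$ a minimal action on $R$, viewed as a constant bundle. Then $\alpha\otimes\mu$ is strictly outer for every bundle $\alpha$.
\end{lemma}
\begin{proof}
The restriction of $\mu$ to $G_x$ is minimal. So an operator commuting with the fields coming from $R$ lies in $N\otimes L^\infty(G_x)$. If it also commutes with those coming from $N$, it is scalar almost everywhere.
\end{proof}

Minimal actions exist for all compact $G$, as infinite tensor products.

\medskip
To integrate over edges we choose them at random. For each of the three open covers in $\K$ fix a locally finite partition of unity $(\rho_i)$ on its base, with each $\rho_i$ compactly supported in an assigned member of the cover. For a point $\eta$ of the base and $\xi\in[0,1)$, take the index $i$ with $\sum_{j<i}\rho_j(\eta)\le\xi<\sum_{j\le i}\rho_j(\eta)$. The point over $\eta$ in the member assigned to $i$ is the \emph{$\xi$-lift} of $\eta$. The lifts of a compact set lie in a compact set. At a given $\eta$, the $\xi$-lift is continuous for all but finitely many $\xi$.

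Let $Z=G\times[0,1)$, with left Haar measure times Lebesgue measure. For $t=(\gamma,\xi)\in Z$ and an edge $g$ put $gt=(\bar g\gamma,\xi)$. For a vertex $y$ we define
\begin{itemize}
\item the vertex $y_t$ as the $\xi$-lift of $\gamma^{-1}\bar y$, so that $s(g)_t=r(g)_{gt}$;
\item the edge $y*t$ as the $\xi$-lift of $(y,\gamma,y_t)$;
\item the triangle $g*t$ as the $\xi$-lift of $(g,\ s(g)*t,\ r(g)*gt)$.
\end{itemize}
These extend every simplex $\Sigma$ to a simplex $\Sigma*t$ with one more vertex, where $t$ refers to the last vertex of $\Sigma$. At a given $\Sigma$ this construction is continuous for almost all $t$. Writing $\alpha^y_t=\alpha_{y*t}$ and $u(g,t)=u(g*t)$, we have
\begin{align}
\alpha_g\,\alpha^{s(g)}_t&=\Ad u(g,t)\circ\alpha^{r(g)}_{gt},\label{eq:tri}\\
\alpha_g(u(h,t))\,u(g,ht)&=\omega(\Delta*t)\,u(\Delta)\,u(k,t).\label{eq:tet}
\end{align}

\begin{lemma}\label{lem:commutant}
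Let $\alpha$ be strictly outer and $y$ a vertex. The elements of $N\otimes B(L^2Z)$ that commute with all fields $t\mapsto\alpha^y_t(a)$ and with all continuous compactly supported functions of $(\gamma^{-1}\bar y,\xi)\in X\times[0,1]$ are exactly those of $L^\infty(Z)$.
\end{lemma}
\begin{proof}
Put $x=\bar y$. Such an element decomposes over $(G_x\backslash G)\times[0,1)$. On the fibre $\{(s\gamma,\xi):s\in G_x\}$ the automorphism $\alpha^y_{(s\gamma,\xi)}$ agrees with $\kappa_s\,\alpha^y_{(\gamma,\xi)}$ up to a Borel family of inner automorphisms. So strict outerness applies in almost every fibre.
\end{proof}

\section{Averaging over amenable actions}\label{sec:avg}

From now on the action of $G$ on $X$ is \emph{amenable} \cite{AD}. We use this in the following form. There is a sequence of continuous functions $f\colon X\times G\to[0,\infty)$, with supports proper over $X$ and $\int f(x,\gamma)\,d\gamma=1$, along which
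\[
\int_G|f(hx,h\gamma)-f(x,\gamma)|\,d\gamma\longrightarrow0
\]
uniformly for $(h,x)$ in compact sets. For one such function we write $f_y(t)=f(\bar y,\gamma)$ and
\[
D_f(g)=\int_Z|f_{r(g)}(gt)-f_{s(g)}(t)|\,dt.
\]

Consider the following data.
\begin{itemize}
\item Bundles $(\beta,u)$ and $(\Theta,U)$ on $\K$, with fibres $P$ and $B$.
\item Unital normal $*$-homomorphisms $\Pi_y\colon P\to B$ with $\Theta_g\Pi_{s(g)}=\Pi_{r(g)}\beta_g$ and $U(\Delta)=\Pi_{r(g)}(u(\Delta))$.
\item A full matrix algebra $F\subset P$ whose unit $q$ has finite trace.
\item Positive contractions $e(y,\xi)\in B$, continuous in $L^1(B)$, which commute with $\Pi_y(F)$ and satisfy $\Tr(e(y,\xi)\Pi_y(a))=\Tr(qa)$ for $a\in P$.
\end{itemize}
We put
\begin{equation}\label{eq:T}
e^y_t=\Theta^y_t(e(y_t,\xi)),\qquad T_y=\Big(\int_Z f_y(t)\,e^y_t\,dt\Big)^{1/2}.
\end{equation}
The map $y\mapsto T_y^2$ is continuous in $L^1$ by dominated convergence. Hence $y\mapsto T_y$ is continuous in $L^2$ by the Powers--St{\o}rmer inequality. Distances below are taken in $L^2(P)$.

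\begin{proposition}\label{prop:avg}
For $a\in P\cap L^2(P)$, a vertex $y$ and an edge $g$ from $y'$ to $y$ we have
\begin{align}
\Tr(T_y^2\,\Pi_y(aa^*))&=\int f_y(t)\,\|\beta^y_t(q)a\|_2^2\,dt,\label{eq:a1}\\
\|[T_y,\Pi_y(a)]\|_2^2&\le4\int f_y(t)\dist(a,\beta^y_tF)^2\,dt,\label{eq:a2}\\
\|T_y\Pi_y(a)-\Pi_y(a)\Theta_g(T_{y'})\|_2^2&\le2D_f(g)\|a\|_2^2\notag\\
&\quad+8\int f_{y'}(t)\dist(a\,u(g,t),\beta^y_{gt}F)^2\,dt.\label{eq:a3}
\end{align}
\end{proposition}
\begin{proof}
The element $e^y_t$ commutes with $\Pi_y(\beta^y_tF)$, and $\Tr(e^y_t\Pi_y(a))=\Tr(\beta^y_t(q)a)$. This gives \eqref{eq:a1}. It also shows that $E_t=(e^y_t)^{1/2}$ satisfies
\[
\|E_t\Pi_y(a)\|_2\le\|a\|_2,\qquad \|[E_t,\Pi_y(a)]\|_2\le2\dist(a,\beta^y_tF).
\]
Now \eqref{eq:a2} follows from Lemma \ref{lem:ineq}(1).

By \eqref{eq:tri} we have $\Theta_g(e^{y'}_t)=U(g,t)\,e^y_{gt}\,U(g,t)^*$. Put $b=\Pi_y(a)$. By the same lemma the left side of \eqref{eq:a3} is at most
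\[
\int\big\|f_y(gt)^{1/2}E_{gt}\,b\,U(g,t)-f_{y'}(t)^{1/2}\,b\,U(g,t)E_{gt}\big\|_2^2\,dt.
\]
Add and subtract $f_{y'}(t)^{1/2}E_{gt}\,b\,U(g,t)$ and use $(\sqrt s-\sqrt{s'})^2\le|s-s'|$.
\end{proof}

Suppose that $P=M$ and that $a$, $y$ and $g$ range over compact sets. We can first choose $f$ so that $D_f$ is small. The vectors $(\beta^y_t)^{-1}(a)$ and $(\beta^y_{gt})^{-1}(a\,u(g,t))$ that occur then lie in a compact subset of $L^2(M)$. So for $F=F_k$ with $k$ large, the right sides of \eqref{eq:a2} and \eqref{eq:a3} are small and \eqref{eq:a1} is close to $\|a\|_2^2$. None of these estimates depends on $e$.

\medskip
We now make a particular choice of $e$. Let $\Lambda$ be a finite group of unitaries of the $\mathrm{II}_1$ factor $F^c=F'\cap qPq$, and let $(\varphi_j)_{j\in J}$ be a finite partition of unity on $X\times[0,1]$. Let $B$ be the algebra of matrices over $P$ indexed by $\Lambda\times J$, with the unnormalized matrix trace. Put $\Theta=\id\otimes\beta$, $\Pi_y(a)=1\otimes a$ and
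\begin{equation}\label{eq:gram}
e(y,\xi)_{(w,j),(w',j')}=\delta_{jj'}\,|\Lambda|^{-1}\varphi_j(\bar y,\xi)\,w^*w'.
\end{equation}
This is a positive contraction. It commutes with $F$ and has partial trace $q$. For $c\in L^1(P)$ let $\|c\|_F$ be the norm of the functional $\Tr(c\,\cdot)$ on $F$.

\begin{proposition}\label{prop:decay}
Let $\beta$ be strictly outer, $c\in L^1(P)$ and $C\subset\K_0$ compact. Suppose that
\[
\int f_y(t)\,\|(\beta^y_t)^{-1}(c)\|_F\,dt<\varepsilon\qquad(y\in C).
\]
Then $\Lambda$ and $(\varphi_j)$ can be chosen so that $\|T_y\,c\,T_y\|_1<\varepsilon$ for all $y\in C$.
\end{proposition}
\begin{proof}
Fix $y$. Let $\pi(a)\in P\otimes B(L^2Z)$ be the field $t\mapsto\beta^y_t(a)$, and view $\varphi_j$ as the function $t\mapsto\varphi_j(\gamma^{-1}\bar y,\xi)$. Let $\zeta\colon L^2(P)\to L^2(P)\otimes L^2(Z)$ be the isometry given by $f_y^{1/2}$. Form the rows
\[
S_j=\big(|\Lambda|^{-1/2}\,\pi(w)\,\varphi_j^{1/2}\zeta\big)_{w\in\Lambda}.
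\]
By \eqref{eq:T} and \eqref{eq:gram}, $T_y$ is block diagonal with blocks $(S_j^*S_j)^{1/2}$. The polar decomposition of $S_j$ therefore gives
\[
\|T_ycT_y\|_1=\sum_j\|S_jcS_j^*\|_1
=\sum_j\Big\|\frac1{|\Lambda|}\sum_w\pi(w)\,\varphi_j^{1/2}\zeta c\zeta^*\varphi_j^{1/2}\,\pi(w)^*\Big\|_1.
\]
By duality this is the supremum of $|\Tr(\zeta c\zeta^*b)|$ over the contractions
\begin{equation}\label{eq:b}
b=\sum_j\varphi_j^{1/2}\,b_j\,\varphi_j^{1/2},
\end{equation}
where each $b_j=\pi(q)b_j\pi(q)$ is a contraction commuting with $\pi(\Lambda)$.

Choose increasing groups $\Lambda_m$ that generate $F^c$, for instance the groups generated by tensor products of Pauli matrices. Choose partitions such that each is the product of the previous one with a further partition, and such that their mesh tends to $0$ in a metric on the one-point compactification. The sets of operators \eqref{eq:b} then decrease with $m$.

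Let $b$ be a weak limit point of operators taken from these sets as $m\to\infty$. It commutes with $\pi(F^c)$. It also commutes with the functions in Lemma \ref{lem:commutant}, since the commutator of such a function with \eqref{eq:b} is bounded by twice its largest oscillation on the support of a $\varphi_j$. As $qPq=F\otimes F^c$, that lemma shows that $b$ is a field $t\mapsto\beta^y_t(b_t)$ of contractions with $b_t\in F$. Thus
\[
|\Tr(\zeta c\zeta^*b)|\le\int f_y(t)\,\|(\beta^y_t)^{-1}(c)\|_F\,dt<\varepsilon.
\]
So for each $y\in C$ the decreasing sequence $\|T_ycT_y\|_1$ eventually drops below $\varepsilon$. Each term is continuous in $y$, and compactness finishes the proof.
\end{proof}

\section{Approximate existence and uniqueness}\label{sec:approx}

We call a bundle \emph{stable} if it has the form $\alpha=\alpha_0\otimes\id_R$, where the fibre $M_0$ of $\alpha_0$ is of type $\mathrm{II}_\infty$. We then identify $M$ with $M_0\otimes R$. Choose isomorphisms $R\otimes R\to R$ that send $a\otimes1$ to $a$ for $a\in R_l$. They induce isomorphisms
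\begin{equation}\label{eq:rho}
\varrho_l\colon M\otimes R\to M
\end{equation}
which carry $\alpha\otimes\id$ to $\alpha$ and satisfy $\varrho_l(a\otimes1)\to a$.

\begin{proposition}\label{prop:dense}
If $\alpha\in\X(\omega)$ is stable, then its perturbations are dense in $\X(\omega)$.
\end{proposition}
\begin{proof}
Let $\beta\in\X(\omega)$. We first embed $\beta$ into a perturbation of an amplification of $\alpha$. Put $B=M\otimes B(L^2Z)$ and $\phi^y_t=\alpha^y_t(\beta^y_t)^{-1}$. Let $\Pi_y(a)$ be the field $t\mapsto\phi^y_t(a)$. Define unitaries $V_g\in B$ by
\[
(V_g\eta)(gt)=z_g(t)\eta(t),\qquad z_g(t)=\phi^{r(g)}_{gt}\big(u^\beta(g,t)\big)\,u^\alpha(g,t)^*.
\]
They are strongly continuous in $g$. Let $(\Theta,U)=V\cdot(\alpha\otimes\id)$. From \eqref{eq:tri} we get
\[
z_g(t)\,\alpha_g\phi^{s(g)}_t(a)\,z_g(t)^*=\phi^{r(g)}_{gt}(\beta_g(a)),
\]
that is, $\Theta_g\Pi_{s(g)}=\Pi_{r(g)}\beta_g$. For a triangle $\Delta$ over $(g,h,k)$, the unitary $U(\Delta)$ is the field whose value at $kt$ is $z_g(ht)\,\alpha_g(z_h(t))\,u^\alpha(\Delta)\,z_k(t)^*$. With $\phi=\phi^{r(g)}_{kt}$, the last identity turns this into
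\[
\phi\big(\beta_g(u^\beta(h,t))u^\beta(g,ht)\big)\cdot
\big(\alpha_g(u^\alpha(h,t))u^\alpha(g,ht)\big)^*u^\alpha(\Delta)u^\alpha(k,t)\cdot\phi\big(u^\beta(k,t)\big)^*.
\]
Apply \eqref{eq:tet} to $\alpha$ and to $\beta$. The two factors $\omega(\Delta*t)$ cancel, and we obtain $U(\Delta)=\Pi_{r(g)}(u^\beta(\Delta))$.

Next we cut this embedding down to a trace-preserving approximate one. Let $(f_{ij})$ be matrix units of $F=F_k$ and $p_0$ a rank one projection on $L^2Z$. Then
\[
e(y,\xi)=\sum_i\Pi_y(f_{i1})(1\otimes p_0)\Pi_y(f_{1i})
\]
satisfies the assumptions of Section \ref{sec:avg}, because the $\phi^y_t$ preserve the trace. Define $T_y$ by \eqref{eq:T}. Let $p_y\in B\otimes L^\infty(0,1)\subset B\otimes R$ be the projection $\lambda\mapsto1_{(\lambda,\infty)}(T_y^2)$, and put
\[
j_y(a)=p_y\,\Pi_y(a).
\]
Then $\|j_y(a)\|_2^2=\Tr(T_y^2\Pi_y(aa^*))\le\|a\|_2^2$. By Lemma \ref{lem:ineq}(2), $p_y$ and hence $j_y(a)$ are continuous in $L^2$.

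Choose a sequence of pairs $(f,F)$ as explained after Proposition \ref{prop:avg}. Along it, that proposition and Lemma \ref{lem:ineq}(2) give $\|j_y(a)\|_2\to\|a\|_2$ and
\[
\|[p_y,\Pi_y(a)]\|_2\to0,\qquad
\|p_{r(g)}\Pi_{r(g)}(a)-\Pi_{r(g)}(a)\Theta_g(p_{s(g)})\|_2\to0.
\]
Hence the $j_y$ are asymptotically $*$-homomorphisms, and in $L^2$ we have
\begin{equation}\label{eq:equiv}
\Theta_g(j_{s(g)}a)-j_{r(g)}(\beta_ga)\to0,\qquad
U(\Delta)\,j_{r(g)}(a)-j_{r(g)}(u^\beta(\Delta)a)\to0.
\end{equation}

We can identify $B\otimes R$ with $M$ so that $\Theta\otimes\id$ becomes a perturbation $\alpha'$ of $\alpha$. Indeed, \eqref{eq:rho} absorbs $R$. If $r_i\in M$ are isometries with $\sum r_ir_i^*=1$, then $a\otimes e_{ij}\mapsto r_iar_j^*$ carries $\alpha\otimes\id_{B(\ell^2)}$ to the perturbation of $\alpha$ by $\sum r_i\alpha_g(r_i^*)$.

Lemma \ref{lem:straight} now gives continuous unitaries $w_y$ with $\|w_yaw_y^*-j_y(a)\|_2\to0$. By \eqref{eq:equiv} the bundles $(\Ad w)^{-1}\cdot\alpha'$ converge to $\beta$, and they are perturbations of $\alpha$.
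\end{proof}

\begin{proposition}\label{prop:unique}
Let $\alpha\in\X(\om\omega)$ be stable and strictly outer, and suppose that $v^n\cdot\alpha\to\alpha$. Then along a subsequence there are continuous $w^n\colon\K_0\to U(M)$ with $v^n\,\iota(w^n)\to1$ in $\PP$.
\end{proposition}
\begin{proof}
Write $\alpha^n=v^n\cdot\alpha$. By \eqref{eq:iota} we need continuous unitaries $w=w^n$ such that, for all $a\in L^2(M)$,
\begin{equation}\label{eq:goal}
\|[w_y,a]\|_2\to0,\qquad\|w_{r(g)}\,a-a\,v^n_g\,\alpha_g(w_{s(g)})\|_2\to0.
\end{equation}
Let $P=M_2(M)$, with $M$ embedded diagonally, and put $\chi=\diag(1,-1)$. Let $\theta^n$ be the perturbation of $\id\otimes\alpha$ by $\diag(1,v^n)$. It is strictly outer and fixes $\chi$.

\smallskip\noindent\emph{Step 1.} Along a subsequence there are finite families of self-adjoint contractions $x_i(y)\in P$, strongly continuous in $y$, with $\sum x_i^2\le1$, such that for all $a\in L^2(M)$
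\begin{gather}
\sum_i\|[x_i(y),a]\|_2^2\to0,\qquad
\sum_i\|x_i(r(g))\,a-a\,\theta^n_g(x_i(s(g)))\|_2^2\to0,\label{eq:k1}\\
\sum_ix_i^2\to1\quad\text{and}\quad\sum_ix_i\chi x_i\to0\quad\text{strongly.}\label{eq:k2}
\end{gather}

Fix $m$, compact sets of vertices and edges, and a tolerance. It suffices to test on the matrix units of $F_m$. Let $p$ be the unit of $F_m$. Choose $f$ and then $F=F_k\subset M$ so that the estimates of Proposition \ref{prop:avg} are small for $\alpha$. They are then small for $\beta=\theta^n$ if $n$ is large, since $\alpha^n\to\alpha$ together with the unitaries on triangles. Moreover
\[
\|((\theta^n)^y_t)^{-1}(\chi p)\|_F\le\|(\alpha^y_t)^{-1}(p)-((\alpha^n)^y_t)^{-1}(p)\|_1,
\]
and this is small for large $n$. Fix such an $n$. By Proposition \ref{prop:decay} we can choose $e$ of the form \eqref{eq:gram} so that $\|T_y\,\chi p\,T_y\|_1$ is small.

Expand $T_y=\sum m_i\otimes x_i(y)$ in an orthonormal basis $(m_i)$ of hermitian matrices. Then $\sum x_icx_i$ is the partial trace of $TcT$. So \eqref{eq:k1} and the first half of \eqref{eq:k2} follow from Proposition \ref{prop:avg}. The second half follows from
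\[
\Big\|\Big(\sum x_i\chi x_i\Big)p\Big\|_2\le\|T\chi pT\|_1^{1/2}+\|[T,p]\|_2.
\]

\smallskip\noindent\emph{Step 2.} We combine the $x_i$ into one element. Put $z_i=(x_i-\chi x_i\chi)/\sqrt2$ and $\eta(c)=\sum z_icz_i$. The $z_i$ anticommute with $\chi$ and satisfy \eqref{eq:k1}. We have $\eta(1)\le2$, and $\eta(1)\to1$ strongly by \eqref{eq:k2}. For $a\in L^2(M)$,
\[
\|\eta(c)a\|_2\le2\|ca\|_2+\sqrt2\,\|c\|\Big(\sum\|[z_i,a]\|_2^2\Big)^{1/2}.
\]
So $\eta$ preserves bounded strongly null sequences.

Let $(s_i)$ be a free standard semicircular family and $S=\sum z_i\otimes s_i$. The moments $\mu_k=(\id\otimes\tau)(S^k)$ satisfy $\mu_0=1$, $\mu_1=0$ and
\[
\mu_k=\sum_{l=0}^{k-2}\eta(\mu_l)\,\mu_{k-2-l}
\]
by \cite{Sp}. By induction they converge strongly to the moments of the semicircle law $\nu$.

The joint moments of the $s_i$ can be approximated by those of self-adjoint matrices \cite{Vo}. For each $n$ there are only finitely many $z_i$, and they are bounded. So we may replace the $s_i$ by self-adjoint elements of $R$ whose Gram matrix is at most $2$, while keeping the convergence of moments, uniformly in $y$ on compact sets. Now $S_y\in P\otimes R$ satisfies the analogue of \eqref{eq:k1} for a single element.

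Let $\psi_L(\lambda)=\max(-1,\min(1,L\lambda))$ and $W=\psi_L(S)$. For fixed $L$, Lemma \ref{lem:ineq}(3) shows that $W$ satisfies the analogue of \eqref{eq:k1} as well. Given $\varepsilon>0$, choose a real polynomial $Q$ with $Q(0)=1$ and $\int Q^2d\nu<\varepsilon$. For large $L$ we have $1-\psi_L^2\le2Q^2$ on the whole real line, so that
\[
\limsup_n\Tr\big(a^*(1-W^2)a\big)\le2\varepsilon\,\|a\|_2^2.
\]
If we let $L\to\infty$ slowly with $n$, then $W^2\to1$ strongly. Since $\psi_L$ is odd,
\[
W=\begin{pmatrix}0&w^*\\w&0\end{pmatrix}.
\]
The contractions $w_y\in M\otimes R$ satisfy \eqref{eq:goal} for $a\in L^2(M)$, and $w^*w\to1$, $ww^*\to1$ strongly.

\smallskip\noindent\emph{Step 3.} Apply $\varrho_l$, with $l$ large depending on $n$. This gives contractions in $M$ with the same properties. By Lemma \ref{lem:halmos} there are continuous unitaries whose difference from these tends to $0$ $*$-strongly. As $\|av^n_g-v^n_ga\|_2\to0$, they still satisfy \eqref{eq:goal}.
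\end{proof}

\section{The classification}\label{sec:class}

\begin{theorem}\label{thm:unique}
Let $G$ act amenably on $X$. Any two stable, strictly outer elements of $\X(\omega)$ lie in the same $\PP$-orbit. Consequently, strictly outer bundles are stably isomorphic if and only if their characteristic classes agree.
\end{theorem}
\begin{proof}
Let $\alpha\in\X(\omega)$ be stable and strictly outer. We show that its orbit is comeagre. Any two such orbits then meet, by Baire's theorem.

Let $\mathcal V$ be a neighbourhood of $1$ in $\PP$. There is an open neighbourhood $\mathcal W$ of $\alpha$ such that every perturbation of $\alpha$ in $\mathcal W$ lies in $\mathcal V\cdot\alpha$. Otherwise we find $v^n\cdot\alpha\to\alpha$ outside $\mathcal V\cdot\alpha$. This contradicts Proposition \ref{prop:unique}, because $v^n\cdot\alpha=v^n\iota(w^n)\cdot\alpha$. By Proposition \ref{prop:dense} the closure of $\mathcal V\cdot\alpha$ therefore contains $\mathcal W$.

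Suppose that the orbit is covered by countably many closed nowhere dense sets. By Baire's theorem in $\PP$, the preimage of one of them under the orbit map contains a translate of some $\mathcal V$. Then $\mathcal V\cdot\alpha$ is nowhere dense, a contradiction. So the orbit is not meagre. It is analytic, hence has the Baire property, and so it is comeagre in some non-empty open set. Since the orbit is dense, the translates of that set form a dense open set. Thus the orbit is comeagre.

Now let two strictly outer bundles have the same class. We pass to a common refinement and multiply the unitaries of one of them by a scalar $2$-cochain, so that the characteristic cocycles agree. After tensoring with $\id_M$ both are stable, and the first part applies. The converse is clear.
\end{proof}

The following special case involves no covers and no twist. It applies, for instance, to a free group acting on its boundary.

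\begin{corollary}\label{cor:boundary}
Let a countable group $G$ act amenably on $X$, and let $\alpha$ and $\beta$ be outer actions of $G$ on $R$. Then there are continuous maps $\sigma\colon X\to\Aut(R\otimes M)$ and $v\colon G\times X\to U(R\otimes M)$ with
\begin{gather*}
v(gh,x)=v(g,hx)\,(\alpha_g\otimes\id)(v(h,x)),\\
\beta_g\otimes\id=\sigma_{gx}\circ\Ad v(g,x)\circ(\alpha_g\otimes\id)\circ\sigma_x^{-1}.
\end{gather*}
\end{corollary}

\begin{theorem}\label{thm:kuiper}
Let $G$ act amenably on $X$, and let $\alpha\in\X(\omega)$ be stable and strictly outer. Then the stabilizer $\mathcal S\subset\PP$ of $\alpha$ is weakly contractible.
\end{theorem}
\begin{proof}
The group $C(S^k,\mathcal S)$ is the stabilizer of the pullback of $\alpha$ to $X\times S^k$. So it suffices to show that $\mathcal S$ is always path connected.

We first show that the image of $\iota$ is dense in $\mathcal S$. Let $\phi=\sigma v\in\mathcal S$. By Lemma \ref{lem:straight} there are $w^n$ with $\Ad w^n\to\sigma$. Then $\phi\,\iota(w^n)^{-1}=\sigma^nv^n$ with $\sigma^n\to\id$, and hence $v^n\cdot\alpha=(\sigma^n)^{-1}\cdot\alpha\to\alpha$. Proposition \ref{prop:unique} gives, along a subsequence, unitaries $\tilde w^n$ with $\phi\,\iota((w^n)^{-1}\tilde w^n)\to1$.

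So we may choose $w_0=1,w_1,w_2,\dots$ with $\iota(w_n)\to\phi$. By taking conditional expectations and using Lemma \ref{lem:halmos}, we may assume that $w_n$ takes values in $M_0\otimes R_{l_n}$ with $l_n$ increasing. Put $d_n=w_n^{-1}w_{n+1}$, so that $\iota(d_n)\to1$. Let $e_\lambda$ be a strongly continuous path of projections from $0$ to $1$ in $R_{l_{n+1}}'\cap R$, and put
\[
d_n(\lambda)=d_ne_\lambda+(1-e_\lambda).
\]
The $e_\lambda$ are fixed by $\alpha$ and commute with $d_n$. For $a\in M_0\otimes R_{l_n}$ we thus have
\[
\Ad d_n(\lambda)(a)-a=(\Ad d_n(a)-a)\,e_\lambda,\qquad v^{d_n(\lambda)}-1=(v^{d_n}-1)\,e_\lambda.
\]
Hence $\iota(d_n(\lambda))\to1$ uniformly in $\lambda$. The paths $\iota(w_nd_n(\lambda))$ concatenate to a path from $1$ to $\phi$.
\end{proof}

It remains to realize all classes. We adapt Wassermann's construction for a point \cite[\S2.1]{Ni1} by using the random lifts.

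\begin{proposition}\label{prop:realize}
If $G$ is compact, then every $3$-cocycle $\omega$ on a cover $\K$ is the characteristic cocycle of a strictly outer bundle with fibre $R$.
\end{proposition}
\begin{proof}
Normalize $Z$ to be a probability space. Let $N=L^\infty(Z^\Z)\rtimes\Z\cong R$ be the crossed product by the shift. It is generated by the functions of $\mathbf t=(t_i)$ and a unitary $W$ that conjugates functions of $t_0$ to functions of $t_1$.

For a vertex $y$ and points $t=(\gamma,\xi)$, $t'=(\gamma',\xi')$ of $Z$, take the $\xi'$-lift of $(y_t,\gamma^{-1}\gamma',y_{t'})$. This edge is the same for $(s(g),t,t')$ and for $(r(g),gt,gt')$. Together with $y*t$ and $y*t'$ it bounds a triangle, and we again take the $\xi'$-lift. In this way every simplex $\Sigma$ extends to a simplex $\Sigma*t*t'$.

Let $\alpha_g$ act on $L^\infty(Z^\Z)$ by translation with $\bar g$ in each coordinate. For an edge $g$ and a triangle $\Delta$ over $(g,h,k)$ put
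\[
\alpha_g(W)=c_gW,\qquad c_g(g\mathbf t)=\omega(g*t_0*t_1),\qquad u(\Delta)(k\mathbf t)=\omega(\Delta*t_0)^{-1}.
\]
The functions $c_g$ and $u(\Delta)$ depend continuously in measure on $g$ and $\Delta$. So $\alpha$ and $u$ are continuous. The cocycle identity on $\Delta*t_0*t_1$ reads
\[
\omega(h*t_0*t_1)\,\omega(g*ht_0*ht_1)=\omega(\Delta*t_0)^{-1}\,\omega(k*t_0*t_1)\,\omega(\Delta*t_1).
\]
This says that $\alpha_g\alpha_h(W)=u(\Delta)\alpha_k(W)u(\Delta)^*$, so $(\alpha,u)$ is a bundle. For a tetrahedron $\Sigma$, the cocycle identity on $\Sigma*t_0$ says that its characteristic cocycle is $\omega$. Finally we tensor with a minimal action and use Lemma \ref{lem:mu}.
\end{proof}

Combining Theorem \ref{thm:unique}, Proposition \ref{prop:realize} and \eqref{eq:exp} we obtain the main theorem.

\begin{theorem}\label{thm:DD}
Let $G$ be a compact Lie group and $X$ a $G$-manifold. The characteristic class is a bijection from the stable isomorphism classes of strictly outer $G$-equivariant $\Out(R)$-bundles over $X$ onto $H^4_G(X,\Z)$. It takes tensor products to sums.
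\end{theorem}

For any compact $G$ and any $X$ the same holds with $H^3_G(X,\T)$ in place of $H^4_G(X,\Z)$.

\section{Comparison with string structures}\label{sec:string}

In this section $G$ is a compact Lie group and $X$ is a $G$-manifold. We fix a minimal action $\mu$ of $G$ and write $\alpha^{\mathrm{st}}=\alpha\otimes\mu\otimes\id_M$. This bundle is stable, and it is strictly outer by Lemma \ref{lem:mu}. Two isomorphisms are \emph{homotopic} if they are the restrictions of an isomorphism over $X\times[0,1]$. A \emph{trivialization} of a $3$-cocycle is a $2$-cochain on some refinement whose coboundary it is. Two trivializations are \emph{equivalent} if they differ by a coboundary on a common refinement.

\begin{proposition}\label{prop:iso}
Let $\alpha$ and $\beta$ be any two bundles. The homotopy classes of isomorphisms $\alpha^{\mathrm{st}}\to\beta^{\mathrm{st}}$ are in bijection with the equivalence classes of trivializations of $\omega^\beta/\omega^\alpha$.
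\end{proposition}
\begin{proof}
An isomorphism $(\sigma,v)$ determines a trivialization $b$, namely the scalar cochain by which the unitaries on triangles differ. If there are any trivializations, their classes form a torsor over $H^3_G(X,\Z)$. This group is homotopy invariant, so the class of $b$ depends only on the homotopy class of the isomorphism.

Every $b$ occurs, by Theorem \ref{thm:unique} applied after multiplying the unitaries of $\beta$ by $b^{-1}$. Suppose that two isomorphisms give equivalent trivializations. After refining the cover and multiplying one of the maps $v$ by scalars, they give the same $b$. They then differ by an element of the stabilizer of $\alpha^{\mathrm{st}}$, and this group is path connected by Theorem \ref{thm:kuiper}.
\end{proof}

Let $K$ be a compact, simple and 1-connected Lie group, and let $\lambda$ generate $H^4(BK,\Z)$. By Theorem \ref{thm:DD} there is a strictly outer $K$-equivariant bundle $\kappa$ over a point with class $\lambda$, and it is unique up to stable isomorphism. One may regard $\kappa$ as a representation of the string 2-group of $K$, weakened to a cocycle on a cover.

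Now let $E\to X$ be a $G$-equivariant principal $K$-bundle. On a sufficiently fine cover its transition functions lift to a map into the cover on which $\kappa$ is defined. Pulling back $\kappa$ gives a $G$-equivariant bundle $\kappa_E$ over $X$. Its characteristic cocycle $\omega_E$ is a cocycle for the Chern--Simons 2-gerbe of $E$, and its class is $\lambda(E)\in H^4_G(X,\Z)$. For $K=\mathrm{Spin}(n)$ with $n\ge5$ this is the equivariant class $\frac12p_1$, up to sign.

An \emph{equivariant string structure} on $E$ is a trivialization of $\omega_E$. For trivial $G$ this is the definition of \cite{Wa}. By \cite{NW} it agrees with lifting $E$ to a string 2-group, and thus with the notions compared in \cite[\S6]{NSW}. Applying Proposition \ref{prop:iso} to the trivial bundle and $\kappa_E$ gives the following.

\begin{theorem}\label{thm:string}
The equivalence classes of equivariant string structures on $E$ are in bijection with the homotopy classes of isomorphisms
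\[
\mu\otimes\id_M\longrightarrow\kappa_E\otimes\mu\otimes\id_M.
\]
In particular, $E$ has an equivariant string structure if and only if these two bundles are isomorphic.
\end{theorem}

\begin{problem}
The tensor factor $R$ in the definition of stability is used to store the semicircular family, the spectral parameter, the convex combinations in Lemma \ref{lem:straight} and the paths in Theorem \ref{thm:kuiper}. For which amenable $G$-spaces is every strictly outer bundle already isomorphic to its tensor product with $\id_R$?
\end{problem}

\appendix
\section{Facts on semifinite factors}

\begin{lemma}\label{lem:ineq}
Let $B$ be a factor and $b\in B$.
\begin{enumerate}
\item Let $h_t$ and $h'_t$ be fields of positive elements of $B\cap L^1(B)$ whose operator norms and $L^1$-norms are integrable, with integrals $h$ and $h'$. Then
\[
\|h^{1/2}b-b\,h'^{1/2}\|_2^2\le\int\|h_t^{1/2}b-b\,h_t'^{1/2}\|_2^2\,dt.
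\]
\item For positive $h,h'\in B\cap L^1(B)$,
\[
\int_0^\infty\|1_{(\lambda,\infty)}(h)\,b-b\,1_{(\lambda,\infty)}(h')\|_2^2\,d\lambda
\le\|h^{1/2}b-b\,h'^{1/2}\|_2\,\|h^{1/2}b+b\,h'^{1/2}\|_2.
\]
\item If $s,s'\in B$ are self-adjoint, $a\in L^2(B)$ and $\psi$ is $L$-Lipschitz, then $\|\psi(s)a-a\psi(s')\|_2\le L\|sa-as'\|_2$.
\end{enumerate}
\end{lemma}
\begin{proof}
In (1) and (2) we may assume $b\in L^2(B)$, by bounded $*$-strong approximation. For (1) expand the squares. The cross term $\Tr(b^*h^{1/2}b\,h'^{1/2})$ is the value at $b$ of the geometric mean of left multiplication by $h$ and right multiplication by $h'$. This is homogeneous and jointly concave in $(h,h')$ by \cite{Li,PW}, and the other two terms are linear.

For (2) and (3) use the joint spectral measure of the commuting left and right multiplications at the vector $b$ or $a$, as in \cite{Co}. In (2) the integrand becomes $|x^2-x'^2|=|x-x'|\,|x+x'|$, and we apply the Cauchy--Schwarz inequality.
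\end{proof}

In the next two lemmas $Y$ is a second countable locally compact Hausdorff space.

\begin{lemma}\label{lem:halmos}
Let $w^n\colon Y\to M$ be $*$-strongly continuous families of contractions with $w^{n*}w^n\to1$ and $w^nw^{n*}\to1$ strongly. Then there are continuous $\tilde w^n\colon Y\to U(M)$ with $\tilde w^n-w^n\to0$ $*$-strongly.
\end{lemma}
\begin{proof}
Choose isometries $r_1,r_2\in B(\ell^2)$ with $r_1r_1^*+r_2r_2^*=1$, such that $r_1$ fixes the first $m$ basis vectors. The Halmos dilation
\[
\tilde w=r_1wr_1^*+r_1(1-ww^*)^{1/2}r_2^*+r_2(1-w^*w)^{1/2}r_1^*-r_2w^*r_2^*
\]
is a continuous family of unitaries. As $m\to\infty$ we have $\|(\tilde w-w)a\|_2\to\|(1-w^*w)^{1/2}a\|_2$, and likewise for the adjoints. Take $m$ large depending on $n$.
\end{proof}

\begin{lemma}\label{lem:straight}
Let $j^n_y$ be linear maps of $M\cap L^2(M)$ into itself which are contractive for both norms, with $y\mapsto j^n_y(a)$ continuous in $L^2$. Suppose that
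\[
\|j^n_y(ab)-j^n_y(a)j^n_y(b)\|_2\to0,\quad\|j^n_y(a^*)-j^n_y(a)^*\|_2\to0,\quad\|j^n_y(a)\|_2\to\|a\|_2.
\]
Then there are continuous $w^n\colon Y\to U(M)$ with $\|w^n_y\,a\,w^{n*}_y-j^n_y(a)\|_2\to0$.
\end{lemma}
\begin{proof}
Fix $k$, a compact set $C\subset Y$ and $\varepsilon>0$. For a continuous unitary-valued $w$ put
\[
\delta_w(y)=\sum_a\|w_yaw_y^*-j^n_y(a)\|_2^2,
\]
where $a$ runs through the matrix units of $F_k$. These functions are continuous and uniformly bounded.

Approximate matrix units are close in $L^2$ to exact ones, and systems of matrix units with the same finite trace are unitarily conjugate. So for large $n$ every point of $C$ has a neighbourhood on which $\delta_w<\varepsilon$ for some constant $w$. Fix such an $n$.

Let $\nu$ be a probability measure on $C$. Choose finitely many disjoint compact subsets of these neighbourhoods that carry almost all of $\nu$, and let $e^{ih_1},\dots,e^{ih_m}$ be the corresponding unitaries. With disjointly supported bump functions $\varphi_l$, the family $w=\exp(i\sum\varphi_lh_l)$ satisfies $\int\delta_w\,d\nu<2\varepsilon$.

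By the Hahn--Banach theorem some convex combination $\sum\lambda_i\delta_{w_i}$ is therefore smaller than $3\varepsilon$ on all of $C$. Choose projections $e_i\in R$ with sum $1$ and $\tau(e_i)=\lambda_i$. For the unitary $w=\sum w_i\otimes e_i$, the error between $w(a\otimes1)w^*$ and $j^n_y(a)\otimes1$ is exactly $\sum\lambda_i\delta_{w_i}$. Applying $\varrho_l$ for large $l$ gives unitaries in $M$ with error smaller than $4\varepsilon$ on $C$. A diagonal argument completes the proof.
\end{proof}

\end{document}
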